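\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\g}{\mathfrak g}
\newcommand{\bz}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sign}{sign}

\title{Quantum invariants of homology spheres\\ and the Rokhlin invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On integral homology 3--spheres, the quantum invariant of any modular category is shown to be either identically 1, or the sign given by the Rokhlin invariant, or \#P--hard to compute. The last case holds whenever the category is not solvable, and one of the first two whenever it is. The proof rests on a formula that replaces surgery on a link by a linear combination of splicings.
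\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

A modular category $\C$ assigns to each closed oriented 3--manifold $M$ its Witten--Reshetikhin--Turaev invariant $\tau_\C(M)$ \cite{RT,Tu}, normalized here by $\tau_\C(S^3)=1$. For $SU(2)$ at the fourth root of unity this is a sum $\tau_4(M)$ over spin structures \cite{KM1}. Kirby and Melvin \cite{KM2} showed that it is NP--hard to compute, by a reduction from the counting problem \#3--SAT. The difficulty disappears if $M$ is an (integral) homology sphere, for then
$$\tau_4(M)=(-1)^{\mu(M)/8}$$
where $\mu(M)\in\{0,8\}$ is the Rokhlin invariant, which can be found in polynomial time.

Galindo \cite{Ga} has recently extended the theorem of Kirby and Melvin, proving a conjecture of Bridges and Samperton \cite{BS}: the invariant $\tau_\C$ is computable in polynomial time if $\C$ is pointed, and is \#P--hard otherwise. His manifolds also have large first homology, and for some categories homology is known to be the only source of difficulty \cite{MS,DMS}. For others it is not. Kuperberg and Samperton \cite{KS} proved that counting homomorphisms from $\pi_1(M)$ to a nonabelian finite simple group is hard even for homology spheres $M$. (See also \cite{Ku,AL} for theories with dense mapping class group representations, and \cite{EM} for hyperbolic manifolds.) Bridges and Samperton \cite[section 1.3]{BS} raise the question of how the classification changes when only homology spheres are allowed.

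This paper answers that question for all modular categories, unitary or not. The dividing line is \emph{solvability} in the sense of Etingof, Nikshych and Ostrik \cite{ENO2}. {\sl If $\C$ is solvable, then $\tau_\C$ agrees on homology spheres with either $1$ or $\tau_4$. If not, then $\tau_\C$ is \#P--hard already on homology spheres} (Theorem \ref{main}). In particular the $SU(2)$ invariant $\tau_r$ is hard on homology spheres for all $r\ge5$ except $r=6$, and so is counting homomorphisms to any nonsolvable finite group.

The main step is a splicing formula, stated in section 1 and applied in section 2. For a category with no nontrivial invertible objects, it writes the invariant of an arbitrary 3--manifold as a short linear combination of invariants of homology spheres. The proof is given in section 4, following the algebra in section 3. Its idea is that on a surface of large genus, a Dehn twist differs from a linear combination of elements of the Torelli group by an operator of relatively small rank.

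\section{Splicing formulas}

Let $\C$ be a modular category over $\mathbb C$; see \cite{Tu,BK,EGNO} for the standard facts recalled here. Write $I$ for its set of simple objects, $d_i$ and $\theta_i$ for their dimensions and twists, $D_i$ for their Frobenius--Perron dimensions, and $S_{ij}$ for the value of the positive Hopf link. The $d_i$ are real and nonzero, the $\theta_i$ are roots of unity, $\overline{S_{ij}}=S_{i^*j}$, and $\C$ is defined over a number field.

A \emph{color} is an element $c=\sum c_i\,i$ of the complexified fusion ring, and $\langle\ \rangle$ denotes the invariant of colored framed links. A zero-framed ring of color $c$ around some strands acts on their $j$--isotypic part by
$$\hat c(j)=\sum_i c_i\,S_{ij}/d_j,$$
and $c\mapsto\hat c$ is an isomorphism onto the algebra of functions on $I$. The Kirby color $\Omega=\sum d_i\,i$ has $\hat\Omega$ supported on the unit object $1$. With framing $+1$, a ring colored $\Omega$ acts by $p_+\theta_j^{-1}$, where $p_\pm=\sum d_i^2\theta_i^{\pm1}\neq0$. If a homology sphere $M$ is surgery on a link $L$ whose linking matrix has $b_+$ positive and $b_-$ negative eigenvalues, then
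\begin{equation}\label{rt}
\tau_\C(M)=p_+^{-b_+}p_-^{-b_-}\langle L(\Omega)\rangle .
\end{equation}

Let $G\subset I$ be the group of invertible objects. For $g\in G$ we have $d_g=\pm1$, and the braiding of $g$ with itself is the scalar $\theta_gd_g$. The double braiding of $g$ with $i\in I$ is a scalar $\chi_i(g)$, and
$$\theta_{gi}=\theta_g\theta_i\chi_i(g),\qquad S_{i,gj}=d_g\chi_i(g)S_{ij}.$$
Call the character $\chi_i$ the \emph{degree} of $i$. Let $I_\chi$ be the set of simple objects of degree $\chi$. Those of trivial degree form a set $I_0$, which spans a fusion subcategory $\C_0$. Put
$$\Omega_0=\sum_{i\in I_0}d_i\,i,\qquad \Delta_0=\sum_{i\in I_0}d_i^2,\qquad e=\frac1{|G|}\sum_{g\in G}d_g\,g .$$
Restricting a color to $I_0$ averages its transform over $G$. Writing $\one$ for indicator functions, we have
\begin{equation}\label{hat}
\hat\Omega_0=\Delta_0\one_G,\qquad \hat e=\one_{I_0}.
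\end{equation}

We say that $\C$ is \emph{reduced} if
\begin{enumerate}
\item[(R1)] $G\subset I_0$, and $g^2=1$ for all $g\in G$,
\item[(R2)] $G$ acts freely on $I_0$,
\item[(R3)] the objects $i\otimes i^*$ with $i\in I_0$ generate $\C_0$.
\end{enumerate}
Deligne products of reduced categories are reduced. We shall see in section 3 that on homology spheres any category can be traded for a reduced one.

Two rules hold in a reduced category. By \eqref{hat}, a ring colored $\Omega_0/\Delta_0$ projects onto the sum of the invertible summands. With (R2) this gives the \emph{cutting rule}: an $\Omega_0$--ring around antiparallel strands colored $i,i'\in I_0$ gives zero if $i'\notin Gi$, while if $i'=i$ it replaces them by a cap and a cup, with a factor $\Delta_0/d_i$. Next, to \emph{couple} two strands colored $i,i'\in I_0$, join their meridians by a band, put a ring around the band, and color both new components $\Omega_0$. By the cutting rule, and with suitable orientations, this multiplies the invariant by
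\begin{equation}\label{couple}
\frac{\Delta_0}{d_id_{i'}}\sum_{y\in I_0}S_{iy}\overline{S_{i'y}}
=\begin{cases}\Delta_0^2/d_i^2&\text{if } i'\in Gi,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
(The sum is the trace of an $\Omega_0$--ring on $i\otimes i'^*$.)

\medskip
A \emph{homology solid torus} is a compact oriented 3--manifold $N$ with the homology of a circle, whose boundary is identified with $\partial(S^1\times D^2)$ so that the meridian is null-homologous in $N$. It is the exterior of a knot in a homology sphere. In a surgery picture one can slide this knot until its linking numbers vanish, and then unknot it by surgeries on crossing circles. Thus $N$ is surgery on a link $J\subset S^1\times D^2$ with unimodular linking matrix whose components have winding number zero. Conversely any such $J$ gives a homology solid torus. The skein class of $J(\Omega)$, normalized as in \eqref{rt}, is a color $c(N)$. Up to a nonzero factor it is the vector that the TQFT assigns to $N$.

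Now \emph{splice} homology solid tori $N_1,\dots,N_k$ into a framed link $L\subset S^3$ of $k$ components, that is, put them in place of the tubular neighborhoods of the components. The result $M$ is surgery on a satellite of $L$ with block diagonal linking matrix. So $M$ is a homology sphere, whatever $L$ may be, and
\begin{equation}\label{splice}
\tau_\C(M)=\langle L(c(N_1),\dots,c(N_k))\rangle .
\end{equation}

Let $W$ be the span of all the colors $c(N)$. It has the following properties.
\begin{enumerate}
\item[(W1)] $W$ is a unital algebra. Indeed $c(N)c(N')=c(NN')$, where $NN'$ is obtained by splicing $N$ and $N'$ into parallel cores of a solid torus.
\item[(W2)] If $c,c'\in W$, then $\sum_j\hat c'(j)c_j\,j\in W$. For this, splice into the core and its meridian.
\item[(W3)] Every $c\in W$ is supported on $I_0$, and so $\hat c$ is $G$--invariant. This is because a meridian with invertible color can be pulled off $J$, whose winding numbers vanish.
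\end{enumerate}

\begin{theorem}\label{span}
If $\C$ is reduced, then $\Omega_0\in eW$.
\end{theorem}

This will be proved in section 4. When $G$ is trivial it says that the Kirby color is a linear combination of homology solid tori. Substituting such a combination in each component of a link gives exponentially many terms. But the theorem also applies to the powers of $\C$, and this allows us to interpolate, in the manner of \cite{JVW}.

\begin{theorem}\label{formula}
Let $\C$ be reduced. There is a polynomial time algorithm which, given a diagram of an even-framed link $L$, produces numbers $\gamma_\ell$ and surgery diagrams of homology spheres $M_\ell$ such that
$$\langle L(\Omega_0)\rangle=\sum_\ell\gamma_\ell\,\tau_\C(M_\ell).$$
If $G$ is trivial, the framings may be arbitrary.
\end{theorem}

\begin{proof}
Let $f_N$ be the restriction of $\hat c(N)$ to $I_0$. The color of $N$ in the Deligne power $\C^{\boxtimes k}$ is $c(N)^{\otimes k}$. So by Theorem \ref{span} and \eqref{hat}, the indicator of $G^k$ in $I_0^k$ is a linear combination of the functions $f_N^{\otimes k}$. In particular, if $y_1,\dots,y_k\in I_0$ are not all in $G$, then
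\begin{equation}
f_N(y_1)\cdots f_N(y_k)\neq f_N(1)^k \tag{$*$}
\end{equation}
for some $N$.

We claim that $N$ can be taken from a finite list that does not depend on $k$. Consider only those $N$ with $f_N(1)\ne0$, and put $r_N=f_N/f_N(1)$. Let $Y\subset I_0$ be the set where no $r_N$ vanishes. For each $y\notin Y$, list one $N$ with $r_N(y)=0$. The vectors $m\in\bz^Y$ for which $\prod r_N(y)^{m_y}$ is a root of unity form a direct summand of $\bz^Y$. The intersection of all these summands is the intersection of finitely many, and we list the corresponding $N$ as well. Suppose that $(*)$ fails on the whole list for some $y_1,\dots,y_k$. Then the $y_t$ lie in $Y$, and $\prod r_N(y_t)$ is a root of unity for every $N$ under consideration. These roots lie in a fixed number field, so their orders divide some $w$. Hence
$$f_N(1)\prod_t f_N(y_t)^w=f_N(1)^{wk+1},$$
and this holds trivially when $f_N(1)=0$. By $(*)$ for $wk+1$ objects, all the $y_t$ lie in $G$. This proves the claim.

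Let $N_1,\dots,N_s$ be the list, let $L$ have $k$ components, and put $x_a=f_{N_a}^{\otimes k}$. There are at most $(k+1)^{|I_0|}$ unordered $k$--tuples $y$ in $I_0$. For each one not contained in $G$, choose $a(y)$ so that $N_{a(y)}$ satisfies $(*)$. Then on $I_0^k$
$$\one_{G^k}=\prod_y\frac{x_{a(y)}-x_{a(y)}(y)}{x_{a(y)}(1,\dots,1)-x_{a(y)}(y)} .$$
Since $s$ is fixed, the product can be expanded in polynomial time as $\sum\beta_\ell\,x_1^{\ell_1}\cdots x_s^{\ell_s}$. With $N^\ell=N_1^{\ell_1}\cdots N_s^{\ell_s}$, it follows from \eqref{hat} that
$$\Omega_0^{\otimes k}=\Delta_0^k\sum_\ell\beta_\ell\,(e\,c(N^\ell))^{\otimes k}.$$
Use this to color $L$. A parallel copy of a component, colored $d_gg$, can be unlinked from all strands of trivial degree and then unknotted. As its framing is even and $\theta_g^2=1$, it contributes $1$. So the factors $e$ may be dropped, and \eqref{splice} applies to the manifold $M_\ell$ obtained by splicing $N^\ell$ into every component of $L$. Its diagram has polynomial size.
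\end{proof}

\section{Complexity}

The category is fixed, the input is a surgery diagram, and the output is an element of a fixed number field. As in \cite{Ga}, a problem is \emph{\#P--hard} if every counting problem in \#P can be solved in polynomial time with an oracle for it. Such a problem is also NP--hard.

A fusion category is \emph{solvable} if it can be built from the trivial category by a sequence of extensions and equivariantizations by groups of prime order. This class is closed under products, subcategories, quotients and Drinfeld centers, and it contains the category of $\Gamma$--graded vector spaces exactly when the finite group $\Gamma$ is solvable \cite[Propositions 4.4 and 4.5]{ENO2}. A solvable category has integral Frobenius--Perron dimension. So all its $D_i^2$ are integers, and it has a pivotal structure with $d_i=D_i$ \cite[section 8]{ENO1}.

\begin{theorem}\label{main}
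Let $\C$ be any modular category, and put $\kappa=(p_+/p_-)^4$.
\begin{enumerate}
\item[\rm(a)] If $\C$ is solvable, then $\kappa=\pm1$ and $\tau_\C(M)=\kappa^{\mu(M)/8}$ for every homology sphere $M$. This can be computed in polynomial time.
\item[\rm(b)] If $\C$ is not solvable, then computing $\tau_\C(M)$ for homology spheres $M$ is \#P--hard.
\end{enumerate}
\end{theorem}

\begin{proof}
The formula in (a) is part of Proposition \ref{reduce} below. A surgery link $L$ for a homology sphere has just one characteristic sublink $C$, found by linear algebra mod 2. Then $\mu(M)=\sigma(L)-C\cdot C+8\,\mathrm{Arf}(C)\pmod{16}$ \cite[section 1]{KM2}, and the Arf invariant can be read off from a Seifert matrix in polynomial time.

For (b), the same proposition lets us assume that $\C$ is reduced and nontrivial. By Theorem \ref{formula} it suffices to show that $\langle L(\Omega_0)\rangle$ is \#P--hard for even-framed links. We use a version of Galindo's graph manifolds \cite{Ga}. Given a graph, take a zero-framed split link with an unknot for each vertex, and a positive and a negative Hopf link for each edge. Band the two components of each Hopf link to the unknots at the two ends of its edge, and put a ring around every band. Finally couple each vertex component to itself. By the cutting rule and \eqref{couple}, the resulting link has invariant
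$$\sum_{i\colon\{\text{vertices}\}\to I_0}\ \prod_{\text{edges }uv}A_{i(u)i(v)},\qquad A_{ij}=\frac{|S_{ij}|^2}{d_i^2d_j^2},$$
times a known power of $\Delta_0$. Bulatov and Grohe \cite{BG} proved that such a sum is \#P--hard whenever $A$ is a nonnegative symmetric algebraic matrix of rank at least two whose graph is connected and not bipartite. Since $A_{1j}=1$ for all $j$, we are done unless every entry of $A$ is $1$.

In that case $\sum_{j\in I_0}|S_{ij}|^2=d_i^2\Delta_0$. By \eqref{couple} this forces $d_i^2=1$ on $I_0$, so $\Delta_0=|I_0|$. Consider the formal codegrees $f_\chi=\sum_{i\in I_0}|\chi(i)|^2$ of the $|I_0|$ characters $\chi$ of the fusion ring of $\C_0$. They are permuted by the Galois group, their reciprocals add up to $1$, and the numbers $\Delta_0/f_\chi$ are algebraic integers \cite[section 2]{Os}. These positive numbers thus have mean $1$ and integral product, so they all equal $1$. Taking $\chi(i)=D_i$ shows that $\C_0$ is pointed. By (R3) it is trivial, and then so is $\C$ by (R1). This is a contradiction.
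\end{proof}

\begin{corollary}
On homology spheres, the $SU(2)$ invariant $\tau_r$ is computable in polynomial time for $r=3,4,6$, and is \#P--hard for all other $r\ge3$.
\end{corollary}

Indeed the fundamental object has $D^2=4\cos^2(\pi/r)$, which is an integer only for these three values. For them the category is respectively pointed, Ising, and a $\bz_2$--extension of $\mathrm{Rep}(S_3)$, hence solvable.

\begin{corollary}\label{tv}
On triangulated homology spheres, the Turaev--Viro invariant of a spherical fusion category is constant if the category is solvable, and is \#P--hard otherwise. In particular, for every nonsolvable finite group $\Gamma$, counting homomorphisms $\pi_1(M)\to\Gamma$ is \#P--complete for homology spheres $M$.
\end{corollary}

This is because the invariant is a constant multiple of $\tau_\C$, where $\C$ is the Drinfeld center \cite{TV}. The center has $p_+=p_-$, and it is solvable exactly when the given category is. A surgery diagram can be turned into a triangulation in polynomial time.

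\medskip\noindent{\bf Remark}\quad
Our reductions use many exact evaluations, and say nothing about approximation. For simple groups $\Gamma$, the reduction in \cite{KS} is of a stronger, almost parsimonious, kind.

\section{Reduced categories: algebra}

\subsection{Removing invertible objects}

The moves in the next proof are familiar. Compare the splitting formulas of \cite{KM1,BBC} and Natale's description of the core of a solvable category \cite{Na}.

\begin{proposition}\label{reduce}
For every modular category $\C$ there are a reduced category $\C'$ and a sign $\epsilon$ such that $\kappa(\C)=\epsilon\,\kappa(\C')$ and
$$\tau_\C(M)=\epsilon^{\mu(M)/8}\,\tau_{\C'}(M)$$
for all homology spheres $M$. Moreover $\C'$ is trivial if and only if $\C$ is solvable.
\end{proposition}

\begin{proof}
Present $M$ by a link $L$ with framings $\pm1$ and vanishing linking numbers. An invertible color sees only linking numbers and framings. So replacing the color $d_i\,i$ on a $\pm1$--framed component by $d_{gi}\,gi$ multiplies the invariant by
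\begin{equation}\label{shift}
(\theta_g\chi_i(g))^{\pm1}.
\end{equation}
There are two ways to make $\C$ smaller.

First suppose that $\C$ has a nontrivial modular subcategory $\mathcal P$ which is pointed or Ising. Then $\C=\mathcal P\boxtimes\C'$ by \cite{Mu}, and both $\tau$ and $\kappa$ are multiplicative. If $\mathcal P$ is pointed, then $\tau_{\mathcal P}(M)=1$ by \eqref{shift}, and $\kappa=1$ since the phase of a quadratic Gauss sum is an eighth root of unity. An Ising category has simple objects $1,\psi,\sigma$ with $\sigma\otimes\sigma=1\oplus\psi$. There are eight braided ones, all nondegenerate and Galois conjugate, and each has two spherical structures. In all cases $\theta_\psi=-1$ and $\theta_\sigma^8=-1$ \cite[Appendix B]{DGNO}, so $\kappa=-1$. By \eqref{shift} the colors $1$ and $\psi$ cancel, leaving $\tau_{\mathcal P}(M)=\langle L_0(\sigma/d_\sigma)\rangle$ where $L_0$ is $L$ with zero framings. This does not depend on the spherical structure, so it is Galois conjugate to $\tau_4(M)=\pm1$, and hence equal to it.

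Next suppose that $G$ contains a \emph{boson}, meaning an element $g$ of prime order $p$ with $d_g=\theta_g=1$. By \eqref{shift}, the colors with $\chi_i(g)\ne1$ cancel from $\langle L(\Omega)\rangle$ and from $p_\pm$. The others span the centralizer of $g$. This has a modularization $\C'$, and the ribbon functor onto $\C'$ takes its Kirby color to a multiple of that of $\C'$ \cite{Br}. So $\tau(M)$ and $\kappa$ are unchanged. Here $\C$ is a $\bz_p$--extension of a $\bz_p$--equivariantization of $\C'$.

Both moves lower the Frobenius--Perron dimension, and in both $\C'$ is solvable if and only if $\C$ is. So assume that neither move applies. We show that $\C$ is reduced.

An element of $G$ of odd prime order would be a boson or would generate a modular subcategory, so there is none. If $g$ had order four, then $g^2$ would have dimension $1$ and hence twist $-1$. Then $\theta_g^4=-1$, and again $g$ would generate a modular subcategory. So $G$ is a vector space over $\bz_2$. The symmetric form $\chi_g(g')$ has no nonzero nondegenerate subspace, so it is trivial. This is (R1). Now $g\mapsto(d_g,\theta_g)$ is a homomorphism to $\{\pm1\}^2$, and it is injective as there are no bosons. If $gi=i$ with $i\in I_0$, then $d_g=\theta_g=1$, which gives (R2).

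Suppose (R3) fails. By the double centralizer theorem \cite{Mu}, some noninvertible $y\in I$ centralizes $i\otimes i^*$ for all $i\in I_0$. Equivalently $y\otimes y^*$ centralizes $\C_0$ \cite[section 3.3]{DGNO}, so it is the sum of those $g\in G$ that fix $y$. These have $d_g=1$, and at most one element $\psi\ne1$ of $G$ has that property. Hence $y\otimes y^*=1\oplus\psi$ and $d_y^2=D_y^2=2$. Since $\End(y\otimes y)$ is two-dimensional, $y\otimes y$ is a sum of two distinct invertible objects. Their dimensions add up to $2$, so they are $1$ and $\psi$. Thus $y$ generates an Ising subcategory, contrary to assumption.

Finally suppose that $\C$ is solvable and nontrivial. Then so is $\C_0$. By (R3) it has no nontrivial grading, so it is an equivariantization by some $\bz_p$. It therefore has an invertible object $g$ of order $p$ with a half-braiding that is trivial on $g\otimes g$. In the absence of gradings, both the half-braiding of an invertible object and the pivotal structure are unique. So $\theta_gd_g=1$ and $d_g=D_g=1$, and $g$ is a boson. This is a contradiction.
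\end{proof}

\subsection{A random walk}

From now on $\C$ is reduced. Choose a set $R$ of representatives for the orbits of $G$ in $I_0$, and put
$$H=\bigoplus_{i\in R}i\otimes i^*,\qquad \lambda=\sum_{i\in R}D_i^2 .$$
By (R1), $g\mapsto\theta_g$ is a character of $G$, which we denote by $\vartheta$.

\begin{lemma}\label{walk}
{\rm(a)} For each $j\in I_0$, $(\dim\Hom(j,H^{\otimes n}))^{1/n}$ tends to $\lambda$.

{\rm(b)} There is a number $z\ne0$ with the following property. For each $\varepsilon>0$ there is $\rho\in(0,\lambda)$ such that
$$\sum\ \prod_{k=2}^{n}\dim\Hom(i_k,i_{k-1}\otimes H)=O(\rho^n),$$
where the sum is over all $i_1,\dots,i_n\in I_\vartheta$ with $|\frac1n\sum\theta_{i_k}-z|\ge\varepsilon$.
\end{lemma}

\begin{proof}
On each $I_\chi$ the matrix $h_{ii'}=\dim\Hom(i',i\otimes H)$ is symmetric, has positive diagonal, and is irreducible by (R3). It has the positive eigenvector $(D_i)$ with eigenvalue $\lambda$. So (a) follows from the Perron--Frobenius theorem.

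The numbers $h_{ii'}D_{i'}/\lambda D_i$ are the transition probabilities of an irreducible Markov chain on $I_\vartheta$, with stationary distribution proportional to $D_i^2$. Let $z$ be the stationary mean of $\theta_i$. Up to a bounded factor, each term in (b) is $\lambda^n$ times the probability of its path. The probability that the average along a path misses $z$ by $\varepsilon$ decays exponentially \cite[section 3.1]{DZ}, and this gives the estimate.

It remains to see that $\sum D_i^2\theta_i\ne0$, summed over $I_\vartheta$. For $\chi\neq\vartheta$, multiplication by a suitable $g\in G$ changes the sign of $\theta_i$ throughout $I_\chi$, so we may sum over all of $I$. Since $i\mapsto D_i$ is a character of the fusion ring, there is an $x\in I$ with $S_{xi}=d_xD_i$ for all $i$. Blowing down a $+1$--framed unknot of color $\Omega$ with two meridians of color $x$ gives
$$d_x^2\sum_{i\in I}D_i^2\theta_i=\sum_{i\in I}\theta_iS_{xi}^2=p_+\theta_x^{-2}\,\overline{S_{xx}}=p_+\theta_x^{-2}d_xD_x\neq0 .\qedhere$$
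\end{proof}

\subsection{Negative dimensions}\label{negalg}

This subsection and subsection \ref{negtop} are needed only when $d_g=-1$ for some $g\in G$, which we assume in both. This never happens for unitary categories. We do not know whether it happens for any reduced category, but the nonpivotal fusion categories of Lin and Zheng \cite{LZ} show that such positivity cannot be taken for granted. The danger is that the contributions of $j$ and $gj$ to a trace might cancel. We show that tangles can tell them apart.

The tool is a lemma on super vector spaces. Subscripts $0$ and $1$ denote even and odd parts. A \emph{contraction} is a map built from given tensors by tensor products, permutations, evaluations and coevaluations.

\begin{lemma}\label{parity}
Let $E_1,\dots,E_s$ be finite-dimensional super vector spaces and $\g=\bigoplus\mathfrak{gl}(E_t)$. Let $X$ be a finite sum of tensor products of the $E_t$ and their duals, and let $F\in X_0$. Suppose there is a $\g_0$--equivariant map $u\colon X_0\times X_1\to\g_1$, polynomial in the first variable and linear in the second, with $u(F,\xi F)=\xi$ for all $\xi\in\g_1$. Then the parity operator $\pi$ of each $E_t$ is a linear combination of contractions of the components of $F$.
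\end{lemma}

\begin{proof}
Let $\xi_1,\dots,\xi_r$ be a basis of $\g_1$. The coordinates $u_1,\dots,u_r$ of $u$ are odd elements of the superalgebra $\mathcal O$ of polynomial functions on $X$. Since $\g_1$ is a self-dual $\g_0$--module, $\Lambda^r\g_1$ is trivial. This has two consequences. First, $u_1\cdots u_r$ is $\g_0$--invariant. Second, $U(\g)/U(\g)\g_0$ is isomorphic, by way of the top coefficient, to the module coinduced from the trivial one. So it contains a $\g$--invariant element
$$v=\xi_1\cdots\xi_r+(\text{combination of shorter products of the }\xi_a);$$
see Gorelik \cite[section 3]{Go}. Thus $v$ carries $\g_0$--invariants to $\g$--invariants in any module.

In particular $v(u_1\cdots u_r\otimes\pi)\in\mathcal O\otimes\End(E_t)$ is $\g$--invariant. The invariants of $\mathfrak{gl}(E)$ in mixed tensor powers of $E$ are spanned by permutations \cite{Se,BR}, so its value at $F$ is a linear combination of contractions. To compute this value, note that the odd coordinates vanish at $F$. The product $u_1\cdots u_r$ has degree $r$ in them, and each $\xi_a$ lowers that degree by at most one. So only the leading term of $v$ contributes, with every factor lowering the degree. The value is $\pm\det(u_a(F,\xi_bF))\,\pi=\pm\pi$.
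\end{proof}

\begin{proposition}\label{tangles}
Let $w$ be a tensor product of objects in $I_0$. The endomorphism of $w$ that acts on each $j$--isotypic part by $\sign(d_j)$ is a linear combination of framed tangles colored in $I_0$.
\end{proposition}

\begin{proof}
Let $\T$ be the subcategory of $\C_0$ spanned by such tangles (closed components allowed), with direct sums and images of idempotents adjoined. Choose $R$ so that $d_x>0$ for $x\in R$. Let $E(w,x)$ be the sum of the invertible summands of $w\otimes x^*$. It is cut out by an $\Omega_0$--ring, so it is an object of $\T$. By (R2), evaluation gives a natural isomorphism
\begin{equation}\label{decomp}
\bigoplus_{x\in R}E(w,x)\otimes x\cong w.
\end{equation}
Its inverse is made of multiples of coevaluations, so it is an isomorphism in $\T$.

Sums of invertible objects have trivial double braiding with all of $\C_0$. They form a symmetric category, which we view as $G$--graded super vector spaces, the parity of $g$ being its self-braiding $\theta_gd_g$. Under \eqref{decomp}, the required endomorphism is parity times twist on each $E(w,x)$. By induction on the length of $w$, each $E(w,x)$ is isomorphic in $\T$ to a sum of products of invertible objects and the objects $E_{xy}^t=E(x\otimes y,t)$ with $x,y,t\in R$. So it is enough to show that the parity operators of the $E_{xy}^t$ lie in $\T$. As $\T$ is closed under contractions, we can use Lemma \ref{parity}.

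The two ways of decomposing $x\otimes y\otimes z$, for $x,y,z\in R$, give isomorphisms
$$\alpha\colon\bigoplus_{s\in R} E_{xy}^s\otimes E_{sz}^t\longrightarrow\bigoplus_{s\in R} E_{yz}^s\otimes E_{xs}^t$$
in $\T$. Let $F$ consist of these, their inverses, and the twists of the $E_{xy}^t$. The map $u$ comes from the averaging argument for Ocneanu rigidity \cite[section 7]{ENO1}.

Take $\xi\in\g_1$ homogeneous of degree $g\in G$, so that $g\ne1$. It defines maps $\xi_{x,y}\colon g\otimes x\otimes y\to x\otimes y$, which extend naturally to all objects $x,y$ of $\C_0$ by \eqref{decomp}. The extra $g$--strand passes freely through everything, and we omit it from the notation. Viewed on $x\otimes y\otimes z$, the action of $\xi$ on $\alpha$ is given by
$$\alpha^{-1}(\xi\alpha)=1\otimes\xi_{y,z}+\xi_{x,y\otimes z}-\xi_{x\otimes y,z}-\xi_{x,y}\otimes1 .$$
Close up the $z$--strand, multiply by $d_z$ and sum over $z\in R$. This is the same as coloring that strand $\Omega_0/|G|$. Let $\eta_x$ be the result of the same operation on $\xi_{x,z}$. The first three terms become $1\otimes\eta_y$, $\eta_x\otimes1$ and $-\eta_{x\otimes y}$, the second by sliding $y$ over the closed strand. They all vanish, because $\eta$ is natural and $\Hom(g\otimes x,x)=0$ for $x\in I_0$. The last term becomes $-(\Delta_0/|G|)\,\xi_{x,y}$.

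Thus $\xi$ is recovered from $\alpha^{-1}(\xi\alpha)$. In terms of tensors, closing the $z$--strand means taking the diagonal block on $E_{xy}^s\otimes E_{sz}^t$, composing with the twist of $E_{sz}^t$, taking the supertrace over that factor, and summing over $t$ with weight $d_t/d_s$. With the weights held constant, this recipe defines an equivariant map $u$ as in Lemma \ref{parity}.
\end{proof}

\section{Reduced categories: topology}

\subsection{State spaces}

Let $\Sigma=\Sigma_n$ be an oriented surface of genus $n$ with one boundary component, and with standard curves $a_k,b_k$ on its handles. Its state space \cite{Tu,BK} is $V=\bigoplus_{j\in I_0}V_j$, where
\begin{equation}\label{state}
V_j=\bigoplus_{i_1,\dots,i_n\in I}\Hom(j,\,i_1\otimes i_1^*\otimes\cdots\otimes i_n\otimes i_n^*).
\end{equation}
A vector is pictured as a coupon in a handlebody, with an arc of color $i_k$ through the handle whose meridian is $a_k$. Colored links in $\Sigma\times[0,1]$ act on each $V_j$. So do mapping classes, and more generally cobordisms of $\Sigma$ to itself that are products over $\partial\Sigma$, up to nonzero scalars independent of $j$.

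Cutting $\Sigma$ along disjoint curves splits $V$ into summands, indexed by a simple object for each curve, called its \emph{flux}. Each summand is the tensor product of the state spaces of the pieces. Where $\gamma$ has flux $i$, the curve $\gamma$ with color $c$ acts by $\hat c(i)$, and the Dehn twist $T_\gamma$ (in the appropriate direction) acts by $\theta_i$.

There is a further splitting, as in the spin theories of Blanchet and Masbaum \cite{BM}. For $g\in G$, let $Z_g(\gamma)$ be the operator of a link $\gamma$ with all components colored $d_gg$. It commutes with all links colored in $I_0$. Oriented saddle moves and trivial circles do not change it, and smoothing a crossing multiplies it by $\theta_g$. So for multicurves in $\Sigma$ it depends only on the homology class, and
$$Z_g(\gamma)Z_{g'}(\gamma)=Z_{gg'}(\gamma),\qquad Z_g(\gamma)Z_g(\gamma')=\theta_g^{\gamma\cdot\gamma'}Z_g(\gamma+\gamma').$$
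The joint eigenspaces of these commuting involutions will be called \emph{sectors}. They are indexed by functions $q$ from $H_1(\Sigma;\bz_2)$ to the characters of $G$ with
$$q(\gamma+\gamma')=q(\gamma)\,q(\gamma')\,\vartheta^{\gamma\cdot\gamma'},$$
and in the sector $q$ the flux of a curve $\gamma$ has degree $q(\gamma)$. Mapping classes permute the sectors through their action on homology.

Let $U=\bigoplus U_j$ be the sector in which all $q(a_k)$ and $q(b_k)$ are trivial. From now on $q$ denotes its index. Thus $q=\vartheta^{q_0}$, where $q_0$ is the $\bz_2$--valued quadratic form vanishing on the $a_k$ and $b_k$. The conditions on the $a_k$ say that $i_k\in I_0$ in \eqref{state}, and by (R2) the $Z_g(b_k)$ permute these summands freely. So averaging the summands with all $i_k\in R$ gives
\begin{equation}\label{sector}
\Hom(j,H^{\otimes n})\cong U_j .
\end{equation}

\subsection{Approximation by homology cylinders}

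A cobordism of $\Sigma$ to itself is a \emph{homology cylinder} if the two inclusions of $\Sigma$ induce the same isomorphism on homology. Let $\A\subset\End(V)$ be spanned by the operators of those homology cylinders that preserve every sector. This algebra contains the operators of the Torelli group, and is normalized by all mapping classes. For an operator $B$ on $U$, put
$$\|B\|=\min_{X\in\A}\ \rk(B-X|_U).$$
Both $\|B+B'\|$ and $\|BB'\|$ are at most $\|B\|+\|B'\|$.

If $q(\gamma)=\vartheta$, then $T_\gamma$ preserves $U$. The Torelli group can measure the ratio of the twists on two homologous curves, though not either twist alone. The next lemma recovers a single twist by comparing it with the average of many others. It plays the part that the results of Dunfield and Thurston \cite{DT} on finite groups play in \cite{KS}.

\begin{lemma}\label{twist}
There is $\rho\in(0,\lambda)$ such that $\|T_\gamma^{-1}\|=O(\rho^n)$, uniformly over all simple closed curves $\gamma\subset\Sigma_n$ with $q(\gamma)=\vartheta$. The approximating operator can be taken in the span of the Torelli group.
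\end{lemma}

\begin{proof}
We may assume that $\gamma$ is nonseparating. Extend it to a symplectic basis $a_1'=\gamma,b_1',\dots,a_n',b_n'$. By adding $\gamma$ to the later basis elements where necessary, and correcting $b_1'$, we can make $q(a_k')$ and $q(b_k')$ trivial for $k\ge2$. Realize this basis by curves. Choose disjoint curves $\gamma_1=\gamma,\gamma_2,\dots,\gamma_n$ so that $\gamma_{k-1}$ and $\gamma_k$ cobound a genus one surface containing $a_k'$ and $b_k'$. The rest of $\Sigma$ is a pair of pants. Cut along these curves and apply \eqref{sector} to each of the handles $2,\dots,n$. This shows that $U_j$ lies in a subspace
$$\bigoplus_{i_1,\dots,i_n\in I_\vartheta}\Hom(j,i_n\otimes i_1^*)\otimes\bigotimes_{k=2}^n\Hom(i_k,i_{k-1}\otimes H)$$
of $V_j$, where $i_k$ is the flux of $\gamma_k$.

The $\gamma_k$ are homologous, so
$$Y=\frac1n\sum_{k=1}^nT_{\gamma_k}T_\gamma^{-1}$$
lies in the span of the Torelli group. It is diagonalizable, and acts on the summand above by $\theta_{i_1}^{-1}\cdot\frac1n\sum\theta_{i_k}$. Take $z$ from Lemma \ref{walk}. Since $z\ne0$, for small $\varepsilon$ there is a function $f$ on $\mathbb C$ that equals $\theta_i^{-1}$ on the $\varepsilon$--disk about $z\theta_i^{-1}$, for every $i$. The operator $f(Y)$ is a polynomial in $Y$. It agrees with $T_\gamma^{-1}$ on every summand with $|\frac1n\sum\theta_{i_k}-z|<\varepsilon$. By Lemma \ref{walk}(b), the remaining summands have total dimension $O(\rho^n)$.
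\end{proof}

Fix this $\rho$. Without unitarity an operator of small rank may have a large trace, so in the next lemma we count eigenvalues instead.

\begin{lemma}\label{trace}
Let $n$ be even, and let $B$ be an idempotent on $U$ preserving each $U_j$. Then there is a color $c\in W$ with
$$c_j=\rk(B|_{U_j})+O(\|B\|+n\rho^n)\qquad\text{for all }j\in I_0.$$
The implied constant depends only on $\C$.
\end{lemma}

\begin{proof}
Since $n$ is even and $q_0$ has Arf invariant zero, there is a system of standard curves $a_k',b_k'$ on all of which $q_0=1$. Let $\Phi=\prod_kT_{a_k'}T_{b_k'}$, the monodromy of a sum of $n$ trefoils. On the homology of each handle it has characteristic polynomial $t^2-t+1$. Hence $\Phi^6$ is in the Torelli group, and $\Phi-1$ is invertible on $H_1(\Sigma;\bz)$. Modulo 2, $\Phi$ permutes $a_k',b_k',a_k'+b_k'$ cyclically. A fixed sector must therefore take the value $\vartheta$ on all three, so $U$ is the only one.

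Compose $\Phi$ with a homology cylinder and glue the two ends together. By the Mayer--Vietoris sequence the result is a homology solid torus with meridian $\partial\Sigma$. By the trace formula for a TQFT, its color is a nonzero multiple of $\sum_j\tr(A|_{V_j})\,j$, where $A$ is the operator of the composite. Sectors moved by $A$ do not contribute to the trace. Therefore
\begin{equation}\label{closure}
\sum_j\tr(A|_{U_j})\,j\in W\qquad\text{for all }A\in\A\Phi .
\end{equation}

Put $r=\|B\Phi^{-1}\|$, which is at most $\|B\|+O(n\rho^n)$ by Lemma \ref{twist}. Choose $A\in\A\Phi$ with $\rk(A|_U-B)=r$. On $U_j$, the multiplicities of $0$ and $1$ as eigenvalues of $A$ are each at least those for $B$ minus $r$. So the multiplicity of $1$ is within $r$ of $\rk(B|_{U_j})$, and at most $2r$ eigenvalues differ from $0$ and $1$.

Let $Q$ be the spectral projection onto the generalized $1$--eigenspace of $A^6$. It is a polynomial in $A^6\in\A$, so $AQ\in\A\Phi$. The trace of $AQ$ on $U_j$ is the sum of those eigenvalues of $A$ that are sixth roots of unity, and so is within $3r$ of $\rk(B|_{U_j})$. Now apply \eqref{closure} to $AQ$.
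\end{proof}

\subsection{Negative dimensions again}\label{negtop}

Assume as in subsection \ref{negalg} that some $d_g=-1$. Call a framed link \emph{plain} if all its components are colored $\Omega_0$.

\begin{lemma}\label{plain}
Let $J$ be a fixed plain link in $\Sigma_h\times[0,1]$. Then $\|J\|=O(\rho^n)$, uniformly over all embeddings $\Sigma_h\subset\Sigma_n$.
\end{lemma}

\begin{proof}
Draw $J$ on the middle level and add a trivial handle at each crossing. The components then lie disjointly on a stabilized surface $\Sigma^+$ of genus $n+O(1)$. Using kinks, we can make each framing one more than the surface framing. The two halves of $\Sigma_n\times[0,1]$ give maps $v\colon V\to V^+$ and $w\colon V^+\to V$, which commute with the $Z_g(\gamma)$ for $\gamma\subset\Sigma_n$. On each new handle, one standard curve bounds a disk below and the other bounds a disk above. So if an operator $X$ on $V^+$ preserves sectors, then $wXv|_U$ depends only on $X|_{U^+}$.

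Up to a scalar, $J$ acts as $wXv$ where $X$ is the product of the operators of its components $K$. These preserve sectors, and on flux $i$ each acts by
$$\frac{p_+}{|G|}\sum_{g\in G}\theta_{gi}^{-1}=p_+\theta_i^{-1}\one_{I_\vartheta}(i).$$
On $U^+$ this is $p_+T_K^{-1}$ if $q(K)=\vartheta$, and zero otherwise. Replace each $T_K^{-1}$ by its approximation from Lemma \ref{twist}. This proves the lemma, since for $X$ in the Torelli group of $\Sigma^+$ the operator $wXv$ comes from a homology cylinder and preserves sectors.
\end{proof}

\begin{lemma}\label{sign}
For any genus $h$, the operator $P$ on $U$ that acts on $U_j$ by $\sign(d_j)$ is a linear combination of plain links in $\Sigma_h\times[0,1]$.
\end{lemma}

\begin{proof}
We first obtain $P$ from links with colors in $I_0$. Consider a tangle from $i_1\otimes i_1^*\otimes\cdots\otimes i_h\otimes i_h^*$ to itself, with all $i_k\in R$. Join its $k$th pair of lower ends by an arc over the $k$th handle. Encircle this arc and the handle by an $\Omega_0$--ring, and join the $k$th pair of upper ends by an arc over the handle outside the ring. By the cutting rule, this link kills the summands of \eqref{state} with other labels in $R$. On the summand $(i_1,\dots,i_h)$ it attaches the tangle to the coupon, up to a nonzero factor. The link commutes with the averaging in \eqref{sector}. So by Proposition \ref{tangles}, $P$ is a linear combination of such links.

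A knot colored $d_gg$ acts on $U$ by $\theta_g^{\delta}$, where $\delta\in\bz_2$ is independent of $g$ and changes with the parity of the framing. Reframing a component of color $i$ only multiplies by a scalar. After doing so if necessary, we may replace its color by $ei$, a multiple of $\sum_{j\in Gi}d_j\,j$. We say that a component with this last color is \emph{labelled} by the orbit $Gi$. Thus $P$ is the action of an element $p$ of the algebra $\mathcal S$ of formal combinations of links whose components are labelled or plain.

It remains to remove the labels. Any map $\sigma\colon I_0/G\to I_0/G$ acts on $\mathcal S$ by relabelling. By \eqref{couple}, a suitable linear combination of repeated couplings of two components gives $1$ if their colors lie in the same orbit and $0$ otherwise. Hence for any labelled link $J$, the sum $\sum_\sigma\sigma J$ over all maps $\sigma$ acts as a combination of plain links. Adding to $J$ a link $J'$ in a ball gives the same conclusion for $\sum_\sigma\langle\sigma J'\rangle\,\sigma J$. The functions $\sigma\mapsto\langle\sigma J'\rangle$ span a unital algebra, which therefore contains the indicator of
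$$\Lambda=\{\sigma:\langle\sigma J'\rangle=\langle J'\rangle\text{ for all }J'\}.$$
So the average $\bar p$ of $\sigma p$ over $\sigma\in\Lambda$ acts as a combination of plain links.

Each $\sigma\in\Lambda$ is bijective, as one sees by coupling two unknots. It also preserves
$$\Tr J=\sum_jd_j\tr(J|_{U_j}).$$
Indeed, embed $\Sigma_h\times[0,1]$ in $S^3$ in the standard way and put a plain ring around each of its $2h$ one-handles. Then $\Tr J$ is a constant multiple of the invariant of the resulting link. (The rings describe the open book with trivial monodromy, and projecting to $U$ cuts their color from $\Omega$ down to $\Omega_0$.)

Write $\Tr=\sum m_Y\chi_Y$, summed over the characters of the distinct composition factors $Y$ of the $\mathcal S$--module $U$. Since $p$ acts as $P$, a given $Y$ occurs only in spaces $U_j$ with $d_j$ of one sign. So $m_Y\neq0$, and $p$ acts on $Y$ by $\sign(m_Y)$. By independence of characters, each $\sigma\in\Lambda$ permutes the $Y$ and preserves the $m_Y$. Hence $\bar p$ also acts on $Y$ by $\sign(m_Y)$. Thus $P$ is the semisimple part of the operator $\bar p$, and is a polynomial in it.
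\end{proof}

\subsection{Proof of Theorem \ref{span}}

We first show that for each $j\in I_0$, some element of $eW$ has nonzero $j$th coefficient. Note that
$$(ec)_j=\frac1{|G|}\sum_{g\in G}d_g\,c_{gj}.$$

If all $d_g=1$, apply Lemma \ref{trace} with $B$ the identity. By \eqref{sector} and Lemma \ref{walk}(a), the numbers $\dim U_{gj}$ grow at the exponential rate $\lambda>\rho$. So $(ec)_j\ne0$ for large even $n$.

If some $d_g=-1$, use Lemma \ref{walk}(a) to fix an even $h$ and a number $\rho'>\rho$ with $\dim\Hom(i,H^{\otimes h})\ge(\rho')^h$ for all $i\in I_0$. Take $n=mh$, and group the handles of $\Sigma_n$ into $m$ disjoint copies of $\Sigma_h$. Let $B$ project onto the part of $U$ where the fluxes around all $m$ copies have positive dimension, and the first $m-1$ of them lie in $G$. By Lemma \ref{sign} and \eqref{hat}, $B$ is a product of $m$ operators, each a fixed combination of plain links in one of the copies. So $\|B\|=O(n\rho^n)$ by Lemma \ref{plain}. The rank of $B$ on $U_i$ is zero if $d_i<0$, and at least $(\rho')^n$ if $d_i>0$. Thus $\sum_gd_g\rk(B|_{U_{gj}})$ has a nonzero term, and all its nonzero terms have the same sign. Again Lemma \ref{trace} gives $(ec)_j\ne0$ for large $n$.

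Taking a generic linear combination, we find $c\in eW$ with $c_j\ne0$ for every $j\in I_0$. The proof ends with a dimension count. Let $\mathcal F$ be the space of restrictions to $I_0$ of transforms of elements of $W$. Since $\hat e=\one_{I_0}$, the transform identifies $eW$ with $\mathcal F$. By (W2) and (W3) there is a linear map
$$\mathcal F\to eW,\qquad \varphi\mapsto\sum_{j\in I_0}\varphi(j)\,c_j\,j .$$
It is injective because no $c_j$ vanishes, and so it is bijective. In particular some $\varphi\in\mathcal F$ is sent to $e$, which lies in $eW$ by (W1). This $\varphi$ has support exactly $G$ and is $G$--invariant, so it is a nonzero multiple of $\one_G$. By \eqref{hat}, the corresponding element of $eW$ is a nonzero multiple of $\Omega_0$. \qed

\end{document}
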